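# A short proof of asymptotic completeness for Rayleigh scattering in the massless Nelson model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Griesemer and Kußmaul proved that, in the weakly coupled massless Nelson model, a state below the ionization threshold is a scattering state if and only if its photon number distribution is tight at large times. We give a short proof of their theorem. It uses no propagation estimates, no minimal velocity bound and no bosons of negative energy. The proof also shows that, under their hypotheses, both conditions hold for every such state. Asymptotic completeness therefore needs no assumption on the photon number.

## 1. Setting and results

Let $\mathfrak h=L^2(\mathbb R^3,dk)$ and $\omega(k)=|k|$. Let $\mathcal F$ be the bosonic Fock space over $\mathfrak h$, with vacuum $\Omega$, number operator $N$, field energy $H_f=d\Gamma(\omega)$ and finite-particle subspace $\mathcal F_{\rm fin}$. On $\mathcal H=L^2(\mathbb R^3,dx)\otimes\mathcal F$ consider
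$$H=H_0+g\phi(w_x),\qquad H_0=-\Delta+V+H_f,\qquad \phi(h)=a(h)+a^*(h).$$
Here $g>0$ and $w_x(k)=e^{-ik\cdot x}|k|^\mu\zeta(|k|)$, with $\zeta\in\mathcal S(\mathbb R)$ and $\mu>0$. As in [GK], we assume that $V_+\in L^2_{\rm loc}$, that $V_-\in L^2+L^\infty$, and that $\inf\sigma(-\Delta+V)$ is a simple isolated eigenvalue.

Let $E=\inf\sigma(H)$. The ionization threshold is
$$\Sigma=\lim_{\rho\to\infty}\inf\{\langle\xi,H\xi\rangle:\ \xi\in D(H),\ \|\xi\|=1,\ \xi=0\text{ for }|x|<\rho\}.$$
Fix $\lambda<\Sigma$. Put $\Pi=\mathbf 1(H<\lambda)$, $\mathcal H_\lambda=\operatorname{Ran}\Pi$ and $\psi_t=e^{-itH}\psi$.

We use three standard facts about the model, all of which are also inputs in [GK].

* **(F1)** $H$ is self-adjoint on $D(H_0)$ and bounded below (Kato–Rellich).
* **(F2)** $e^{\beta|x|}\Pi$ is bounded for some $\beta>0$ [Gr, Theorem 1].
* **(F3)** For small $g$, $E$ is a simple eigenvalue [BFS, Sp2], and its normalized eigenvector $\psi_{gs}$ lies in $D(N^n)$ for all $n$ [BHLMS].

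The scattering identification is defined by $I(\xi\otimes a^*(f_1)\cdots a^*(f_n)\Omega)=a^*(f_1)\cdots a^*(f_n)\xi$. On the sector with $m$ and $l$ photons in the two factors, it is $\binom{m+l}{l}^{1/2}$ times symmetrization. Hence
$$\|I(\xi\otimes\eta)\|\le C_n\|(N+1)^{n/2}\xi\|\,\|\eta\|\quad\text{if $\eta$ has at most $n$ photons.}\tag{1}$$

A vector $\psi$ is a *scattering state* if for each $\varepsilon>0$ there is $\eta\in\mathcal F_{\rm fin}$ such that
$$\|\psi_t-I(e^{-itE}\psi_{gs}\otimes e^{-itH_f}\eta)\|<\varepsilon\quad\text{for all large }t.\tag{S}$$
The photon number condition of [GK] is
$$\|\mathbf 1(N\ge m)\psi_t\|\to0\qquad(m,t\to\infty).\tag{N}$$
Their spectral hypothesis involves the second quantized dilation generator $A$.

**(v)** For all $f\in C_0^\infty(E,\lambda)$, $\theta<1/2$ and $\psi\in D(A)$,
$$\|\mathbf 1(N=0)e^{-itH}f(H)\psi\|=O(t^{-\theta})\|\langle A\rangle\psi\|\qquad(t\to\infty).$$

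**Theorem A** (Griesemer–Kußmaul [GK, Theorem 1.1]). *Let $\mu>1/2$ and $\lambda<\Sigma$, let $g$ be small enough, and assume* (v). *Then $\psi\in\mathcal H_\lambda$ is a scattering state if and only if it satisfies* (N).

### Previous results

Asymptotic completeness is known for massive bosons or an infrared cutoff [DG, FGS2], for the harmonic oscillator in the dipole approximation and its perturbations [Ar, Sp1], and for the weakly coupled massless spin-boson model [DGK].

For the massless Nelson model, Gérard [Ge] obtained completeness results on subspaces of states with finitely many photons in $\{|y|\ge ct\}$, where $y$ is the photon position. Faupin and Sigal [FS] proved completeness assuming a time-uniform bound on the expectation of $N$ or of $d\Gamma(\omega^{-1})$.

To my knowledge, Theorem A is the best result for this model, and the proof in [GK] is the simplest so far. That proof adds bosons of negative energy and uses Gérard's bound on the growth of $\langle\psi_t,N\psi_t\rangle$. It then establishes two propagation estimates and a minimal escape estimate, with Helffer–Sjöstrand commutator expansions along the way.

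### What is new

We prove the following without any of those tools.

**Theorem B.** *Let $\mu>0$ and $\lambda<\Sigma$.*

1. *Let $g$ be any coupling for which the conclusion of* (F3) *holds and $H$ has no eigenvalue in $(E,\lambda)$. Then every $\psi\in\mathcal H_\lambda$ is a scattering state and satisfies* (N).
2. *If $g$ is small enough, depending only on $V,w,\lambda$, and* (v) *holds, then $H$ has no eigenvalue in $(E,\lambda)$.*

Theorem A follows, because under its hypotheses both sides of the equivalence are true.

The proof rests on two observations.

First, split the photons into an inner and an outer part by a partition that is *transported by the free dynamics*. Its free Heisenberg derivative vanishes. The corresponding wave operator therefore exists by Cook's method, with an error controlled by the field energy instead of $N$.

Second, apply Duhamel's formula towards the future for outgoing photons and towards the past for incoming ones. This shows that at late times the inner photons are described by one bounded operator $B$, however large the inner region is. The inner system then stays close to a fixed finite-dimensional space, and the RAGE argument forces it into bound states.

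The splitting map on Fock space is that of [DG]. Asymptotic annihilation operators go back to [HK]; see also [FGS1]. The radial position operator $i\partial_\omega$ is used in [JP, Ge, GK]. Combining an in/out decomposition with the RAGE theorem is the idea of Enss [En]. A two-sided Duhamel formula is used to obtain compactness for nonlinear Schrödinger equations in [Ta].

### Notation

Inner products are antilinear in the first argument. Write $h_t=e^{-it\omega}h$. Let $\mathfrak h_\omega=D(\omega^{-1/2})$, with norm $\|h\|_\omega=\|(1+\omega^{-1})^{1/2}h\|$. Recall that
$$\|a(h)\xi\|\le\|\omega^{-1/2}h\|\,\|H_f^{1/2}\xi\|,\qquad \|\phi(h)\xi\|\le2\|a(h)\xi\|+\|h\|\,\|\xi\|.\tag{2}$$
Since $\|\langle x\rangle^2(H_f+1)^{1/2}\psi\|^2\le\|\langle x\rangle^4\psi\|\,\|(H_f+1)\psi\|$, (F1) and (F2) give
$$\|\nabla_x\psi\|+\|\langle x\rangle^2(H_f+1)^{1/2}\psi\|\le C\|\psi\|\qquad(\psi\in\mathcal H_\lambda).\tag{3}$$
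Fix an orthonormal basis $(e_i)$ of $\mathfrak h$ in $C_0^\infty(\mathbb R^3\setminus\{0\})$. Let $q_n$ be the projection onto $\{e_1,\dots,e_n\}^\perp$, so that $q_n\to0$ strongly.

## 2. Incoming and outgoing photons

**Lemma 1.** *There are self-adjoint operators $j_0,j_\infty$ on $\mathfrak h$, bounded also on $\mathfrak h_\omega$, with $j_0^2+j_\infty^2=1$, such that the operators $j_\#(s)=e^{-is\omega}j_\#e^{is\omega}$ have the following properties.*

(a) *$j_0(s)\to1$ and $j_0(-s)\to0$ strongly on $\mathfrak h$ as $s\to+\infty$.*

(b) *There is $\kappa\in L^1(0,\infty)$, depending only on $w$, such that for $s>0$*
$$\|(1-j_0(s))w_x\|_\omega+\|j_\infty(s)w_x\|_\omega+\|j_0(-s)w_x\|_\omega\le\kappa(s)\langle x\rangle^2 .$$

*Proof.* Identify $\mathfrak h$ with $L^2(\mathbb R_+\times S^2)\subset L^2(\mathbb R\times S^2)$ by $h\mapsto\omega h(\omega\sigma)$. On the larger space let $r=i\partial_\omega$, so that $e^{is\omega}re^{-is\omega}=r+s$.

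Choose a real $\chi\in C_0^\infty(\frac12,2)$ such that the functions $\chi_n=\chi(2^{-n}\omega)$ satisfy $\sum_{n\in\mathbb Z}\chi_n^2=1$ for $\omega>0$. Define operators on $\mathfrak h$ by
$$p_\pm=\sum_{n\in\mathbb Z}\chi_n\mathbf 1(\pm r>0)\chi_n .$$
Then $p_\pm\ge0$ and $p_++p_-=1$. At most two of the $\chi_n$ are nonzero at any point, so for $s\ge0$
$$\|p_\pm e^{\pm is\omega}h\|_\omega^2\le C\sum_n(1+2^{-n})\|\mathbf 1(|r|>s)\chi_nh\|^2 .\tag{4}$$
Taking $s=0$ shows that $p_\pm$ are bounded on $\mathfrak h_\omega$. By dominated convergence in (4) and density, $p_\pm e^{\pm is\omega}\to0$ strongly on $\mathfrak h$ as $s\to+\infty$.

For $h=w_x$, the function $v_n=\chi_nh$ equals $\chi_n\omega^{\mu+1}\zeta(\omega)e^{-i\omega\sigma\cdot x}$. We have
$$(1+4^ns^2)\|\mathbf 1(|r|>s)v_n\|\le\|v_n\|+4^n\|\partial_\omega^2v_n\|\le C\langle x\rangle^2\min(2^{n(\mu+3/2)},1).$$
Indeed, for $n\le0$ each derivative costs a factor of at most $C2^{-n}\langle x\rangle$, and for $n>0$ we use $\zeta\in\mathcal S$. Thus (4) gives $\|p_\pm e^{\pm is\omega}w_x\|_\omega\le\kappa(s)\langle x\rangle^2$, where
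$$\kappa(s)=C\sum_n\frac{\min(2^{n(\mu+1)},1)}{1+4^ns^2},\qquad \int_0^\infty\kappa=\frac{C\pi}{2}\sum_n\min(2^{n\mu},2^{-n})<\infty .$$

Finally, put $j_0=\cos(\frac\pi2p_+)=\sin(\frac\pi2p_-)$ and $j_\infty=\sin(\frac\pi2p_+)$. By the power series, $1-j_0$ and $j_\infty$ have the form $bp_+$, and $j_0$ has the form $bp_-$, where in each case $b$ is bounded on both $\mathfrak h$ and $\mathfrak h_\omega$. This gives (a) and, after enlarging $C$, (b). ∎

## 3. The photons that remain near the atom

Define the closed operator $\mathbf a:D(N^{1/2})\to\mathfrak h\otimes\mathcal H$ by $\mathbf a\psi=\sum_ie_i\otimes a(e_i)\psi$. Then $\|\mathbf a\psi\|=\|N^{1/2}\psi\|$ and $\langle h|\mathbf a=a(h)$, where $\langle h|$ is the partial inner product in the factor $\mathfrak h$. One-photon operators act on this factor.

Define bounded operators from $\mathcal H$ to $\mathfrak h\otimes\mathcal H$ by
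$$(G\psi)(x)=g\,w_x\otimes\psi(x),\qquad G(s)=e^{is(\omega+H)}Ge^{-isH}.$$
Integrals of $G(s)$ are taken in the strong sense. For bounded $b$ on $\mathfrak h$ and $\psi\in\mathcal H_\lambda$,
$$\|bG(s)\psi\|\le g\Big(\sup_x\langle x\rangle^{-2}\|be^{is\omega}w_x\|\Big)\|\langle x\rangle^2\psi_s\|.\tag{5}$$

### Duhamel's formula

For $h\in C_0^\infty(\mathbb R^3\setminus\{0\})$ we have $[H,a(h)]=-a(\omega h)-g\langle h,w_x\rangle$ as forms on $D(H)$. Integrating gives
$$e^{itH}a(h_t)\psi_t=a(h)\psi-i\int_0^t\langle h|G(s)\psi\,ds\qquad(\psi\in D(H)).\tag{6}$$
By (2), this extends to all $h\in\mathfrak h_\omega$.

Suppose also that $\psi\in D(N^{1/2})$. Taking $h=e_i$ in (6) and summing the squared norms shows that $\psi_t\in D(N^{1/2})$. Formula (6) can then be rewritten as
$$\mathbf a\psi_t=e^{-it(\omega+H)}\mathbf a\psi-i\int_{-t}^0G(s)\psi_t\,ds.\tag{7}$$
In particular, $\mathbf a\psi_t$ is continuous in $t$ and grows at most linearly. By Fourier inversion, $f(H)\psi\in D(N^{1/2})$ for $f\in C_0^\infty(-\infty,\lambda)$. Hence
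$$\mathcal D=\mathcal H_\lambda\cap D(N^{1/2})$$
is dense in $\mathcal H_\lambda$ and invariant under $e^{-itH}$.

The next lemma collects standard facts, which we prove for completeness.

**Lemma 2.** *For $h\in\mathfrak h_\omega$ and $\psi\in\mathcal H_\lambda$, the limits $a_\pm(h)\psi=\lim_{t\to\pm\infty}e^{itH}a(h_t)\psi_t$ exist. Moreover:*

(a) *$a_\pm(h)\psi_t\to0$ as $t\to+\infty$;*

(b) *$a_+(h)\psi\in\mathcal H_\lambda$.*

*Proof.* For $h\in C_0^\infty(\mathbb R^3\setminus\{0\})$, two integrations by parts in $\omega$ give $|\langle h_s,w_x\rangle|\le C_h\langle x\rangle^2s^{-2}$. So the limits exist by (3) and (6). The uniform bound $\|a(h_t)\psi_t\|\le C\|\omega^{-1/2}h\|\|\psi\|$ extends this to $h\in\mathfrak h_\omega$ and passes to the limits. From the definition,
$$a_\pm(h_t)\psi_t=e^{-itH}a_\pm(h)\psi.\tag{8}$$

(a) The antilinear map $Lf=a_\pm(\omega^{1/2}f)\psi$ extends boundedly to $\mathfrak h$. By Fatou's lemma,
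$$\sum_i\|Le_i\|^2\le\sup_t\sum_i\|a(\omega^{1/2}e^{-it\omega}e_i)\psi_t\|^2=\sup_t\|H_f^{1/2}\psi_t\|^2<\infty .$$
So $L$ is compact. By (8), $\|a_\pm(h)\psi_t\|=\|L(e^{it\omega}\omega^{-1/2}h)\|$. This tends to zero because $e^{it\omega}\to0$ weakly.

(b) By density, we may assume $\psi=\mathbf 1(H\le\lambda')\psi$ with $\lambda'<\lambda$. Let $\xi\perp\mathcal H_\lambda$. The function
$$F(z)=\langle e^{-i\bar zH}\xi,\ a_+(e^{-i\bar z\omega}h)\,e^{-izH}\psi\rangle$$
is holomorphic for $\operatorname{Im}z>0$ and continuous up to the real axis. By (8) it is constant on that axis, hence everywhere. Since $|F(i\beta)|\le Ce^{-\beta(\lambda-\lambda')}\to0$ as $\beta\to\infty$, we get $\langle\xi,a_+(h)\psi\rangle=F(0)=0$. ∎

### The operator $B$

By (3), (5) and Lemma 1(b), for each $R\ge0$,
$$\int_0^\infty\|(1-j_0)G(s)\Pi\|\,ds<\infty,\qquad\int_{-\infty}^0\|j_0(R)G(s)\Pi\|\,ds<\infty.\tag{9}$$
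For the second integral we used $\|j_0(R)e^{is\omega}w_x\|=\|j_0(R+s)w_x\|$. We can therefore define a bounded operator $B:\mathcal H_\lambda\to\mathfrak h\otimes\mathcal H$ by
$$B=i\int_0^\infty(1-j_0)G(s)\,ds-i\int_{-\infty}^0j_0G(s)\,ds .$$

The set $\{\langle x\rangle^{-2}w_x:x\in\mathbb R^3\}$ is relatively compact in $\mathfrak h$, and a strongly convergent sequence of operators converges uniformly on compact sets. So (5), (9) and dominated convergence give, for any sequence $c_n\to0$ strongly on $\mathfrak h$,
$$\|c_nB\|\to0,\qquad\int_{-\infty}^0\|c_nj_0(R)G(s)\Pi\|\,ds\to0.\tag{10}$$

**Proposition 3.** *As $t\to+\infty$:*

(a) *$a(h)\psi_t-\langle h|B\psi_t\to0$ for all $\psi\in\mathcal H_\lambda$ and $h\in\mathfrak h_\omega$;*

(b) *$j_0(R)(\mathbf a-B)\psi_t\to0$ for all $\psi\in\mathcal D$ and $R\ge0$.*

*Proof.* (a) Use (6) for $(1-j_0)h$ with $t\to+\infty$, and for $j_0h$ with $t\to-\infty$. Adding the results gives
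$$a(h)-\langle h|B=a_+((1-j_0)h)+a_-(j_0h)\quad\text{on }\mathcal H_\lambda.$$
Now apply Lemma 2(a).

(b) By (a) with $h=j_0(R)e_i$, we have $(1-q_n)j_0(R)(\mathbf a-B)\psi_t\to0$ for each $n$. For the remaining part, (7) gives, when $\|\psi\|=1$,
$$\|q_nj_0(R)(\mathbf a-B)\psi_t\|\le\|j_0(R-t)\mathbf a\psi\|+\int_{-\infty}^0\|q_nj_0(R)G(s)\Pi\|\,ds+\|q_nj_0(R)B\|.$$
The first term tends to zero as $t\to\infty$, by Lemma 1(a). The other two do not depend on $t$, and tend to zero as $n\to\infty$ by (10). ∎

## 4. The wave operator

Identify $\mathcal F\otimes\mathcal F$ with the Fock space over $\mathfrak h\oplus\mathfrak h$. The map $j(s)h=(j_0(s)h,j_\infty(s)h)$ is an isometry, and so is
$$J(s)=\Gamma(j(s)):\mathcal H\to\mathcal H\otimes\mathcal F .$$
The following standard identities are immediate on products of creation operators applied to the vacuum:
$$J(s)\phi(h)=\phi(j(s)h)J(s),\qquad a(u)J(s)=J(s)a(j(s)^*u),\tag{11}$$
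$$J(s)^*=I\big(\Gamma(j_0(s))\otimes\Gamma(j_\infty(s))\big).\tag{12}$$
Here $h\in\mathfrak h$ and $u\in\mathfrak h\oplus\mathfrak h$. Put
$$\tilde H=H\otimes1+1\otimes H_f,\qquad W_s=e^{is\tilde H}J(s)e^{-isH}.$$

**Proposition 4.** *On $\mathcal H_\lambda$, the isometries $W_s$ converge in operator norm to an isometry $W$ as $s\to+\infty$.*

*Proof.* Let $\tilde H_0=H_0\otimes1+1\otimes H_f$. By the definition of $j(s)$,
$$W_s=(e^{is\tilde H}e^{-is\tilde H_0})\,J(0)\,(e^{isH_0}e^{-isH}).$$
Let $\psi\in\mathcal D$, and differentiate weakly against vectors in $D(\tilde H)$. Since $\psi_s\in D(N^{1/2})$, (11) gives
$$\frac d{ds}W_s\psi=ig\,e^{is\tilde H}\big[(\phi(w_x)\otimes1)J(s)-J(s)\phi(w_x)\big]\psi_s=ig\,e^{is\tilde H}\phi(u)J(s)\psi_s,$$
where
$$u=\big((1-j_0(s))w_x,\,-j_\infty(s)w_x\big),\qquad j(s)^*u=(j_0(s)-1)w_x .$$
Apply (2), (11) and Lemma 1(b) at each $x$, and then (3). This yields
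$$\|\phi(u)J(s)\psi_s\|\le3\kappa(s)\|\langle x\rangle^2(H_f+1)^{1/2}\psi_s\|\le C\kappa(s)\|\psi\|.$$
Since $\mathcal D$ is dense, $\|(W_{s'}-W_s)\Pi\|\le Cg\int_s^{s'}\kappa$ for $s'>s>0$. As $\kappa$ is integrable, the claim follows. ∎

Let $P$ be the projection onto the closed span of all eigenvectors of $H$.

**Proposition 5.** *For every $\psi\in\mathcal H_\lambda$, $((1-P)\otimes1)W\psi_t\to0$ as $t\to+\infty$.*

*Proof.* By density, we may take $\psi\in\mathcal D$ with $\|\psi\|=1$. The operator
$$K=\mathbf 1(-\Delta+x^2\le m)\,\mathbf 1(N\le m)\,\Gamma(1-q_n)$$
is a finite-rank projection on $\mathcal H$. It is a product of three commuting projections, so
$$1-K\le m^{-1}(-\Delta+x^2+N)+d\Gamma(q_n).$$
By (3) and the second identity in (11),
$$\|((1-K)\otimes1)J(R)\psi_t\|^2\le m^{-1}\big(C+\|j_0(R)\mathbf a\psi_t\|^2\big)+\|q_nj_0(R)\mathbf a\psi_t\|^2 .$$
Proposition 3(b) therefore gives
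$$\limsup_{t\to\infty}\|((1-K)\otimes1)J(R)\psi_t\|^2\le\frac{C+\|B\|^2}{m}+\big(\|q_nB\|+\|(1-j_0(R))B\|\big)^2 .$$

Let $\varepsilon>0$. By (10) and Lemma 1(a), we can fix $m,n,R_0$ so that the right side is at most $\varepsilon^2$ for all $R\ge R_0$. Thus one projection $K$ works for all large $R$. Enlarge $R_0$ so that also $\|(W_R-W)\Pi\|\le\varepsilon$ for $R\ge R_0$. Since $J(R)\psi_{t+R}=e^{-iR\tilde H}W_R\psi_t$, we obtain
$$\limsup_{t\to\infty}\big\langle W\psi_t,\big((1-e^{iRH}Ke^{-iRH})\otimes1\big)W\psi_t\big\rangle\le4\varepsilon^2\qquad(R\ge R_0).$$
These expectations lie in $[0,1]$. By Fatou's lemma, the same bound holds with $e^{iRH}Ke^{-iRH}$ replaced by its average
$$K_T=\frac1T\int_{R_0}^{R_0+T}e^{iRH}Ke^{-iRH}\,dR .$$

By the mean ergodic theorem in the Hilbert–Schmidt class, $K_T$ converges in norm as $T\to\infty$. The limit $\bar K$ is compact, satisfies $0\le\bar K\le1$, and commutes with $e^{itH}$. Its eigenspaces for nonzero eigenvalues are finite-dimensional and invariant under $e^{itH}$, so they are spanned by eigenvectors of $H$. Hence $\bar K\le P$, and
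$$\limsup_{t\to\infty}\|((1-P)\otimes1)W\psi_t\|^2\le4\varepsilon^2 .$$
Since $\varepsilon$ was arbitrary, the claim follows. ∎

It remains to see that only eigenvalues below $\lambda$ contribute.

**Lemma 6.** *If $H\varphi=\nu\varphi$ with $\nu\ge\lambda$, then $W\mathcal H_\lambda\perp\varphi\otimes\mathcal F$.*

*Proof.* Let $\psi\in\mathcal H_\lambda$. By Lemma 1(a), $\Gamma(j_0(s))\to1$ strongly. So (12) gives
$$\langle\varphi\otimes\Omega,W\psi\rangle=\lim_{s\to\infty}\langle e^{-is\nu}\Gamma(j_0(s))\varphi,\psi_s\rangle=\langle\varphi,\psi\rangle=0 .$$
For $h\in\mathfrak h_\omega$, (11) gives
$$(1\otimes a(h))W_s\psi=W_s\,e^{isH}a((j_\infty h)_s)\psi_s .$$
Let $s\to\infty$, using Lemma 2(b), Proposition 4 and the closedness of $a(h)$. The result is
$$(1\otimes a(h))W\psi=Wa_+(j_\infty h)\psi\in W\mathcal H_\lambda .$$
Thus $W\mathcal H_\lambda$ is orthogonal to $\varphi\otimes\Omega$ and invariant under $1\otimes a(h)$. It is therefore orthogonal to all vectors $\varphi\otimes a^*(f_1)\cdots a^*(f_n)\Omega$ with $f_i\in\mathfrak h_\omega$. These are total in $\varphi\otimes\mathcal F$. ∎

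## 5. Proof of Theorem B

### Part 1

Let $\psi\in\mathcal H_\lambda$ and $\varepsilon>0$. By hypothesis, every eigenvector with eigenvalue below $\lambda$ is a multiple of $\psi_{gs}$. So Lemma 6 gives $(P\otimes1)W\psi_\tau\in\psi_{gs}\otimes\mathcal F$ for all $\tau$. By Proposition 5, there are $\tau$ and $\eta'\in\mathcal F_{\rm fin}$ such that
$$\|W\psi_\tau-\psi_{gs}\otimes\eta'\|<\varepsilon .$$
The same inequality holds with $W_s$ in place of $W$ for all large $s$. Apply the contraction $J(s)^*e^{-is\tilde H}$ and use (12):
$$\big\|\psi_{\tau+s}-I\big(e^{-isE}\Gamma(j_0(s))\psi_{gs}\otimes e^{-isH_f}\Gamma(j_\infty)\eta'\big)\big\|<\varepsilon .$$
The operator $\Gamma(j_0(s))$ commutes with $N$ and tends strongly to $1$. By (1) and (F3), replacing it by $1$ causes an error that tends to zero as $s\to\infty$. This proves (S), with error $2\varepsilon$, for
$$\eta=e^{i\tau(E+H_f)}\Gamma(j_\infty)\eta'\in\mathcal F_{\rm fin}.$$
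So $\psi$ is a scattering state.

Condition (N) follows by the elementary argument of [GK, Section 2]. Suppose (S) holds and $\eta$ has at most $n$ photons. Since $I$ adds photon numbers, (1) gives, for all large $t$ and all $m$,
$$\|\mathbf 1(N\ge m)\psi_t\|\le\varepsilon+C_n\|\mathbf 1(N\ge m-n)(N+1)^{n/2}\psi_{gs}\|\,\|\eta\| .$$
The last term does not depend on $t$ and tends to zero as $m\to\infty$. ∎

### Part 2

Suppose $H\varphi=\nu\varphi$ with $\|\varphi\|=1$ and $\nu\in(E,\lambda)$. By density, (v) implies that $\mathbf 1(N=0)e^{-itH}f(H)\to0$ strongly. Choosing $f(\nu)=1$ gives $\mathbf 1(N=0)\varphi=0$.

On the other hand, $\varphi_t=e^{-it\nu}\varphi$, so Proposition 3(a) gives $a(e_i)\varphi=\langle e_i|B\varphi$ for all $i$. Hence $\varphi\in D(N^{1/2})$. By (5) and Lemma 1(b),
$$1\le\|N^{1/2}\varphi\|=\|B\varphi\|\le2g\|\kappa\|_{L^1}\|\langle x\rangle^2\varphi\|.\tag{13}$$
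To reach a contradiction for small $g$, it suffices to bound $\|\langle x\rangle^2\varphi\|$ independently of $g$ and $\varphi$. This is the usual Agmon argument.

Let $\Sigma_0$ be the threshold at $g=0$. The expectations of $H$ in $\xi$ and in $(-1)^N\xi$ have mean $\langle\xi,H_0\xi\rangle$. Therefore $\Sigma\le\Sigma_0$, and so $\lambda<\Sigma_0$. By (2), $H\ge(1-Cg)H_0-C'g$ with constants independent of $g$. Hence there are $\rho,\gamma>0$, independent of $g$, such that for all small $g$
$$\langle\xi,(H-\lambda)\xi\rangle\ge\gamma\|\xi\|^2\quad\text{if $\xi\in D(H)$ vanishes for $|x|<\rho$.}$$
For real $F\in C_0^\infty(\{|x|>\rho\})$, the identity $[[H,F],F]=-2|\nabla F|^2$ now gives
$$\gamma\|F\varphi\|^2\le\langle F\varphi,(H-\nu)F\varphi\rangle=\big\||\nabla F|\varphi\big\|^2 .$$
If $|\nabla F|\le1$, applying this first to $F^2$ and then to $F$ yields
$$\gamma^2\|F^2\varphi\|^2\le4\gamma\|F\varphi\|^2\le4 .$$
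Let $F$ tend pointwise to $(|x|-\rho)_+$. By Fatou's lemma, $\|(|x|-\rho)_+^2\varphi\|\le2/\gamma$. This is the required uniform bound, and (13) is impossible for small $g$. ∎

This completes the proof of Theorem B, and with it the proof of Theorem A.

**Remark.** The proof gives tightness of the photon number distribution. It does not give the uniform bound on $\langle\psi_t,N\psi_t\rangle$ assumed in [FS]. Smallness of $g$ is used only for (F3) and in Part 2, and hypothesis (v) only in Part 2.
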